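\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\nrm}[1]{\lVert #1\rVert_1}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Adversarial Recovery of Band-Limited Signals via Least Absolute Deviation: The Sharp Form of Logan's Phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of a signal whose spectrum lies in an interval of length $W$, from an observation containing integrable noise and arbitrary outliers on an adversarially chosen set $T$. Logan showed in 1965 that least absolute deviation removes the outliers exactly when $W|T|<1/2$, and the best constant in the underlying pointwise estimate raises this to about $0.924$. We prove that stable recovery holds whenever $W|T|<1$, and that it can fail when $W|T|=1$. The sharp threshold is therefore one Nyquist interval. We also find the sharp thresholds for trigonometric polynomials with $N$ consecutive frequencies, namely a fraction $1/(N+1)$ of the circle, and for polynomials of degree $n$ on $[-1,1]$, namely the length $1-\cos(\pi/(n+2))$. For $m$ equispaced samples, the number of correctable errors is $m/(N+1)$ up to an absolute additive constant. The main step is a second variation argument, which shows that among all sets of a given measure an interval can capture the largest share of the $L^1$ norm.
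\end{abstract}

\section{Introduction}

Restoring a signal that has been overwritten on an unknown set is an old problem. It arises in the removal of clicks from recordings, in transmission under impulsive noise, and in polynomial fitting with faulty data. Mathematically, a signal $f_0$ in a known linear space $V\subset L^1(\Omega)$ is observed as
\begin{equation}\label{model}
b=f_0+\omega+z,\qquad z=0\ \text{outside a set }T\text{ with }|T|\le s.
\end{equation}
Here $\omega\in L^1(\Omega)$ is dense noise and $z\in L^1(\Omega)$ is the outlier. Both $T$ and $z$ may be chosen with full knowledge of $f_0$, and $z$ may be arbitrarily large. The least absolute deviation (LAD) estimator solves
\begin{equation}\label{lad}
\min_{f\in V}\ \nrm{f-b}.
\end{equation}

The classical case is the space of integrable functions with spectrum in an interval of length $W$. Logan \cite{Logan} discovered that, when $\omega=0$ and $Ws<1/2$, the program \eqref{lad} returns $f_0$ exactly. Donoho and Stark \cite{DS89} placed this \emph{Logan phenomenon} in their theory of uncertainty principles, and it became a forerunner of decoding by linear programming \cite{CT}. Its proof bounds the mass of $f$ on $T$ by $|T|\,\lVert f\rVert_\infty$. This step always loses something, and it leaves open the question:
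\begin{center}
\emph{How large a set of adversarial outliers can \eqref{lad} remove?}
\end{center}

For Gaussian measurements, questions of this kind have exact answers. The threshold is about $0.239$ for linear measurements \cite{DMT,KP}. Huang, Li and Xu \cite{HLX} obtained about $0.2043$ and $0.1185$ for amplitude and intensity measurements. Their method compares the mass of the largest entries of a residual with the mass of all the others, and minimizes the difference over all residuals. The threshold is the zero of this \emph{minimum balance function}, and a minimizing residual supplies the matching attack.

In this paper we apply that method to Logan's problem. In \cite{HLX}, rotation invariance reduces the minimization to at most two parameters. No such reduction is available for band-limited functions, whose large values may be spread over any number of separate peaks. We show that an optimal adversary uses only one peak, and this allows us to compute the zero of the balance function.

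\subsection{Our Contributions}

We prove that the sharp threshold in Logan's phenomenon is $Ws=1$, with an explicit error bound under dense noise. We obtain the sharp thresholds for trigonometric and algebraic polynomials in every degree, and we determine the decoding radius of the sampled trigonometric code up to an additive constant. All of these follow from one structural result: for every value of $s$, the $L^1$ concentration on sets of measure $s$ is maximized by intervals.

\subsection{Comparisons to Related Work}

The constant $1/2$ in \cite{Logan,DS89} comes from $\lVert f\rVert_\infty\le W\nrm f$. H\"ormander and Bernhardsson \cite{HB} showed that the best constant in this inequality is $0.5409\ldots$, which gives recovery for $Ws<0.924$. This is the best earlier condition on the measure of $T$ that we know, and no pointwise estimate can improve it. Donoho and Logan \cite{DL} gave conditions on the local density of $T$. These cover some sets of infinite measure and are not comparable with our theorem. We do not address their sharpness, nor spectra that are not intervals.

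Benyamini, Kro\'o and Pinkus \cite{BKP} studied the same threshold for general spaces $V$ and estimated it for trigonometric and algebraic polynomials. Nakatsukasa and Townsend \cite{NT} proved exact recovery on $[-1,1]$ for $s<(n+1)^{-2}$. The order $n^{-2}$ was known to be correct. We find the exact value, which is asymptotic to $\pi^2/(2n^2)$. For $m$ samples and $N$ frequencies, the condition of \cite{DS89} allows fewer than $m/(2N)$ errors.

In $L^2$, Donoho and Stark conjectured that intervals maximize concentration, and proved this for $Ws\le0.8$ \cite{DS93}. A solution of the $L^2$ problem was announced by Abreu and Speckbacher \cite{AS}. We know that work only through its abstract, which describes a theorem on the circle followed by a limit to the line. We follow the same two-stage plan, and there may be further overlap of technique. An $L^2$ statement does not give the $L^1$ concentration that governs \eqref{lad}.

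Several of our ingredients are not new. The half-mass criterion for LAD is classical \cite{Logan,DS89,BKP}, and we use it in the formulation of \cite{HLX}. The orthogonality of square waves to low frequencies, and the functions obtained by deleting zeros from a cosine or a Chebyshev polynomial, are standard in $L^1$ approximation. They treat a single interval. Our contribution is the passage to arbitrary sets.

\subsection{Notations and Preliminaries}

We write $|E|$ for Lebesgue measure and $\T=\R/2\pi\mathbb Z$. Functions may be complex-valued. The three signal spaces are as follows.
\begin{itemize}
\item $\cB_W$ consists of the $f\in L^1(\R)$ for which $\hat f(\xi)=\int f(x)e^{-2\pi ix\xi}dx$ vanishes outside $[-W/2,W/2]$.
\item $\cV_D$ is the span of $e^{i(j-D/2)\theta}$, $0\le j\le D$, with $\Omega=\T$. We put $N=D+1$.
\item $\cP_n$ consists of the polynomials of degree at most $n$, with $\Omega=[-1,1]$.
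\end{itemize}
We assume $D,n\ge1$. Modulation does not change $|f|$, so $\cB_W$ represents any band of length $W$, and $\cV_D$ represents any $N$ consecutive frequencies. For odd $D$ the elements of $\cV_D$ change sign under $\theta\mapsto\theta+2\pi$, but every expression that we sum or integrate over $\T$ is periodic. If $g\in\cV_D$ and $g(\xi)=0$, then $g/\sin((\theta-\xi)/2)\in\cV_{D-1}$.

We use two published inequalities. The first is Bernstein's inequality in $L^1$ \cite{Zyg}:
\begin{equation}\label{bern}
\nrm{f'}\le \tfrac D2\nrm f,\qquad f\in\cV_D .
\end{equation}
The second is the Remez inequality of Tikhonov and Yuditskii \cite{TY}. If $f\in\cV_D$ and $|f|\le y$ outside a subset of $\T$ of measure $s<2\pi$, then
\begin{equation}\label{remez}
\lVert f\rVert_\infty\le y\,T_D(\sec(s/4)),
\end{equation}
where $T_D$ is the Chebyshev polynomial of the first kind. These two inequalities are needed only for the explicit constants and for the sampled problem. We set $C_0=\cosh(\pi/2)<2.51$.

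\subsection{Organization}

Section \ref{results} states the main results, and Section \ref{frame} reduces them to the balance function. Section \ref{analysis} proves that intervals are optimal and locates the zero of the balance function. Section \ref{proofs} completes the proofs, and Section \ref{examples} gives examples. Two elementary facts are proved in the appendices.

\section{Main Results}\label{results}

Throughout, $f_\star$ denotes any element of $V$ with $\nrm{f_\star-b}\le\nrm{f_0-b}$. In particular, it may be any solution of \eqref{lad}.

\subsection{Adversarial Robust Recovery for Band-Limited Signals}

\begin{theorem}\label{thmB}
Let $V=\cB_W$ and $Ws<1$. For every observation \eqref{model},
\[
\nrm{f_\star-f_0}\le\frac{2C_0}{1-Ws}\,\nrm\omega .
\]
In particular, if $\omega=0$, then $f_0$ is the unique solution of \eqref{lad}.
\end{theorem}

The next theorem shows that the threshold cannot be raised.

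\begin{theorem}\label{thmBfail}
Let $V=\cB_W$, $\omega=0$ and $Ws\ge1$. For every $f_0$ there is an outlier supported on an interval of length $s$ for which $f_0$ is not the unique solution of \eqref{lad}. If $Ws>1$, the outlier can be chosen so that $f_0$ is not a solution at all.
\end{theorem}

\subsection{Adversarial Robust Recovery for Trigonometric Polynomials}

\begin{theorem}\label{thmT}
Let $V=\cV_{N-1}$ and $s^*=2\pi/(N+1)$. If $s<s^*$, then
\[
\nrm{f_\star-f_0}\le\frac{2C_0}{1-s/s^*}\,\nrm\omega .
\]
If $\omega=0$ and $s\ge s^*$, then for every $f_0$ some outlier prevents $f_0$ from being the unique solution. If $s>s^*$, some outlier prevents it from being a solution.
\end{theorem}

\begin{remark}
Theorem \ref{thmT} gives a Fourier counterpart of the intensity threshold in \cite{HLX}. If $P_0$ has $n\ge2$ consecutive frequencies, then $|P_0|^2\in\cV_{2n-2}$. Hence minimizing $\nrm{|P|^2-b}$ recovers the intensity $|P_0|^2$ from any outlier fraction below $1/(2n)$. This fraction is sharp, because by the Fej\'er--Riesz theorem every real element of $\cV_{2n-2}$ is a difference of two intensities.
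\end{remark}

Now suppose that $f_0\in\cV_{N-1}$ is observed only at the nodes $\theta_i=2\pi i/m$, $0\le i<m$. Let $k(m,N)$ be the largest $k$ such that, for every $f_0$ and every alteration of at most $k$ samples, $f_0$ is the unique minimizer of $\sum_i|f(\theta_i)-b_i|$.

\begin{corollary}\label{cor}
For all $m\ge N+1$,
\[
\Big\lfloor\frac m{N+1}\Big\rfloor-4\ \le\ k(m,N)\ \le\ \Big\lceil\frac m{N+1}\Big\rceil-1 .
\]
\end{corollary}

\subsection{Adversarial Robust Recovery for Algebraic Polynomials}

\begin{theorem}\label{thmP}
Let $V=\cP_n$ and $s^*=1-\cos(\pi/(n+2))$. If $s<s^*$, then $\nrm{f_\star-f_0}\le C\nrm\omega$, where $C$ depends only on $n$ and $s$. If $\omega=0$ and $s\ge s^*$, then for every $f_0$ some outlier prevents $f_0$ from being the unique solution. If $s>s^*$, some outlier prevents it from being a solution.
\end{theorem}

\section{A Framework for Adversarial Recovery}\label{frame}

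\subsection{Robust Outlier Bound Condition}

The following definition is the analogue, for function spaces, of those in \cite{HLX}.

\begin{definition}[Minimum Balance Function]
Put
\[
\lambda(s)=\sup_{f\in V\setminus\{0\}}\ \sup_{|E|\le s}\frac{\int_E|f|}{\nrm f},\qquad
\cM(s)=\inf_{f\in V\setminus\{0\}}\ \inf_{|E|\le s}\frac{\int_{E^c}|f|-\int_E|f|}{\nrm f}=1-2\lambda(s).
\]
The space $V$ satisfies the \emph{robust outlier bound} (ROB) condition at $s$ if $\cM(s)>0$.
\end{definition}

\subsection{Outlier Separation and Adaptive Attacks}

\begin{lemma}\label{sep}
If $\cM(s)>0$, then $\nrm{f_\star-f_0}\le2\nrm\omega/\cM(s)$.
\end{lemma}
\begin{proof}
Let $h=f_\star-f_0$. On $T$ we have $|h-\omega-z|-|\omega+z|\ge-|h|$. Off $T$ we have $|h-\omega|-|\omega|\ge|h|-2|\omega|$. Integration gives
\[
0\ge\nrm{f_\star-b}-\nrm{f_0-b}\ge\cM(s)\nrm h-2\nrm\omega.\qedhere
\]
\end{proof}

\begin{lemma}\label{attack}
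Let $h\in V\setminus\{0\}$ and $\int_I|h|=\frac12\nrm h$. Take $T\supset I$, $\omega=0$ and $z=h\mathbf 1_T$. Then the loss of $f_0+h$ in \eqref{lad} is at most that of $f_0$, and it is strictly smaller if $|T|>|I|$.
\end{lemma}
\begin{proof}
The two losses are $\int_{T^c}|h|$ and $\int_T|h|$, respectively. The function $h$ is analytic, so it is nonzero almost everywhere.
\end{proof}

The last lemma of this section bounds the mass on a single interval.

\begin{lemma}\label{cert}
Let $f\in V$ be real. Let $S$ be a real function with $|S|\le1$ and $\int Sf=0$, and suppose that $S$ is constantly $1$ or constantly $-1$ on an interval $I$. If $E\subset I$ is an interval with $|E|<|I|$, and $f$ has no zero in $\overline E$, then $\int_E|f|<\frac12\nrm f$.
\end{lemma}
\begin{proof}
Enlarge $E$ to a strictly longer interval $E'\subset I$ on which $f$ has constant sign. Then $\int_E|f|<\int_{E'}|f|=|\int_{E'}Sf|=|\int_{\Omega\setminus E'}Sf|\le\int_{\Omega\setminus E}|f|$.
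\end{proof}

\section{Analysis of the ROB Condition}\label{analysis}

\subsection{The Worst Corruption Set Is an Interval}

Let $V$ be $\cV_D$ or $\cP_n$, and let $0<s<|\Omega|$. Call $(f,E)$ an \emph{extremal pair} if $f\in V\setminus\{0\}$, $|E|=s$ and $\int_E|f|=\lambda(s)\nrm f$. Such pairs exist, because $f\mapsto\max_{|E|=s}\int_E|f|$ is continuous on the compact unit sphere of $V$.

\begin{theorem}\label{interval}
Let $(f,E)$ be an extremal pair.
\begin{itemize}
\item[(a)] Up to a constant factor, $f$ is real. It has $D$ simple zeros on $\T$ if $V=\cV_D$, and $n$ simple zeros in $(-1,1)$ if $V=\cP_n$.
\item[(b)] Up to a null set, $E=\{|f|>t\}$ for some $t>0$, and this set is a single arc or interval.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{interval}}

The proof has four steps. We first record how $E$ constrains every extremal function, and use this to prove (a). We then compute the second variation. Finally we show that each component of $E$ contributes one direction of increase, while the constraint $|E|=s$ can remove only one such direction.

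\medskip
\noindent{\bf Step 1: Extremal functions do not vanish on $E$.}
Write $\lambda=\lambda(s)$. We have $\lambda<1$, since nonzero elements of $V$ have finitely many zeros. We have $\lambda>s/|\Omega|$, since $V$ contains a function of nonconstant modulus. Thus $|f|$ is nonconstant, and all its level sets are finite.

The set $E$ maximizes $\int_E|f|$ among sets of measure $s$. So, after changing it by a null set, we may assume $E=\{|f|>t\}$ with $t>0$. Put
\[
w=\mathbf 1_E-\lambda,\qquad \Phi(g)=\int_\Omega w|g| .
\]
Then $\Phi\le0$ on $V$ and $\Phi(f)=0$. If $g\ne0$ and $\Phi(g)=0$, then $(g,E)$ is also extremal, and the same reasoning applies to $g$. By continuity, there is $t_g>0$ such that
\begin{equation}\label{level}
|g|\ge t_g\ \text{ on }\overline E,\qquad |g|\le t_g\ \text{ on }\Omega\setminus\overline E .
\end{equation}

\medskip
\noindent{\bf Step 2: The zeros of $f$.}
Let $f_\alpha=\operatorname{Re}(e^{i\alpha}f)\in V$. Since $|f|=\frac14\int_0^{2\pi}|f_\alpha|\,d\alpha$, the nonpositive continuous function $\alpha\mapsto\Phi(f_\alpha)$ has integral zero. It therefore vanishes identically. Fix $x_0\in E$ and choose $\alpha$ with $f_\alpha(x_0)=0$. By \eqref{level}, $f_\alpha\equiv0$. Hence $f$ is a constant multiple of a real function, and we assume from now on that it is real.

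Suppose that $f$ does not have the zeros described in (a). By Lemma \ref{factor} in Appendix \ref{appA}, $f=qr$ with $q,r$ real and $r\ge0$ on $\Omega$, where
\[
(q,r)\in\cV_{D-2}\times\cV_2,\qquad\text{or}\qquad(q,r)\in\cP_{n-2}\times\cP_2,\qquad\text{or}\qquad(q,r)\in\cP_{n-1}\times\cP_1.
\]
Let $R$ be the space of real elements of $\cV_2$, $\cP_2$ or $\cP_1$, respectively. Define the linear functional $L(\rho)=\int w|q|\rho$ on $R$. For $\rho\ge0$ we have $L(\rho)=\Phi(q\rho)\le0$, and $L(r)=0$.

Since $|r-\varepsilon|=r-\varepsilon+2(\varepsilon-r)_+$ and $r$ has finitely many zeros,
\[
0\ge\Phi\big(q(r-\varepsilon)\big)=-\varepsilon L(1)+o(\varepsilon)\qquad(\varepsilon\downarrow0).
\]
So $L(1)=0$. For any $\rho\in R$ the functions $1\pm\varepsilon\rho$ are nonnegative when $\varepsilon$ is small, and hence $L\equiv0$. It follows that \eqref{level} holds for $g=q\rho$, for every nonzero $\rho\ge0$ in $R$.

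In the first two cases we can choose such a $\rho$ with a zero in $E$, which contradicts \eqref{level}. In the third case, $\rho=1\mp x$ gives the same contradiction if $\pm1\in\overline E$. Otherwise $a=\min\overline E$ and $b=\max\overline E$ lie in $(-1,1)$, and \eqref{level} gives $|g(a)|=|g(b)|>0$ for both $g=q$ and $g=(1+x)q$. This forces $a=b$, which is impossible. Part (a) is proved.

By (a), $f$ is a constant times a product of factors $\sin((\theta-x_j)/2)$, or of factors $x-x_j$. Hence $(\log|f|)''<0$ away from the zeros. Let $E_1,\dots,E_K$ be the components of $E$, and let $a_k<b_k$ be the endpoints of $E_k$. Each component has one of two types.
\begin{itemize}
\item An \emph{inner component} lies between two consecutive zeros. It contains exactly one critical point $\xi_k$, and $f''(\xi_k)/f(\xi_k)<0$.
\item An \emph{end component} occurs only for $\cP_n$, and is of the form $(a_k,1]$ or $[-1,b_k)$. We put $\xi_k=1$ or $\xi_k=-1$, respectively. The modulus $|f|$ increases towards $\xi_k$, and $f'(\xi_k)\neq0$.
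\end{itemize}
The components have disjoint closures. Call an endpoint of a component \emph{free} unless it is an endpoint of the domain $[-1,1]$. At a free endpoint, $|f|=t$ and $f'\ne0$.

\medskip
\noindent{\bf Step 3: First and second variation.}
Let $H=w\sgn f$. Differentiating $\Phi(f+\varepsilon g)$ at $\varepsilon=0$ gives
\begin{equation}\label{first}
\int_\Omega Hg=0\qquad\text{for all real }g\in V .
\end{equation}
The function $H$ is a step function. Its jump set $X$ consists of the free endpoints and the zeros of $f$, and its jump at $x\in X$ is
\[
\kappa_x=\sgn f'(x)\ \text{ at a free endpoint},\qquad \kappa_x=-2\lambda\sgn f'(x)\ \text{ at a zero}.
\]
Let $V^+=\cV_D$ on the circle, and $V^+=\{h\in\cP_{n+1}:h(\pm1)=0\}$ on the interval. We apply \eqref{first} to $h'$ and integrate by parts to get
\begin{equation}\label{quad}
\sum_{x\in X}\kappa_xh(x)=0\qquad\text{for all real }h\in V^+ .
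\end{equation}

For real $g,\tilde g\in V$, define
\[
Q(g,\tilde g)=\sum_{x\in X}\kappa_x\frac{g(x)\tilde g(x)}{f'(x)},\qquad
\ell(g)=\sum_{b_k\text{ free}}\frac{g(b_k)}{f'(b_k)}-\sum_{a_k\text{ free}}\frac{g(a_k)}{f'(a_k)} .
\]
We claim that
\begin{equation}\label{second}
\ell(g)=0\quad\Longrightarrow\quad Q(g,g)\le0 .
\end{equation}
To prove this, form $E_\varepsilon$ by moving each free endpoint $e$ to $e+\varepsilon v_e$, where $v_e=-g(e)/f'(e)$. Since $\ell(g)=0$, we have $|E_\varepsilon|=s$ for small $\varepsilon$. With $\sigma=\sgn f(e)$,
\[
\int_e^{e+\varepsilon v_e}|f+\varepsilon g|
=\varepsilon tv_e+\varepsilon^2\sigma\Big(\tfrac12f'(e)v_e^2+g(e)v_e\Big)+O(\varepsilon^3)
=\varepsilon tv_e-\frac{\varepsilon^2}2\,\frac{g(e)^2}{\sigma f'(e)}+O(\varepsilon^3).
\]
This integral is added at right endpoints, where $\sigma f'<0$, and subtracted at left endpoints, where $\sigma f'>0$. The terms $\varepsilon tv_e$ cancel because $\ell(g)=0$. Thus
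\[
\int_{E_\varepsilon}|f+\varepsilon g|=\int_E|f|+\varepsilon\int_Eg\sgn f+\frac{\varepsilon^2}2\sum_{e\text{ free}}\frac{g(e)^2}{|f'(e)|}+O(\varepsilon^3).
\]
The zeros of $f$ are simple and interior, so also
\[
\nrm{f+\varepsilon g}=\nrm f+\varepsilon\int_\Omega g\sgn f+\varepsilon^2\sum_{f(x)=0}\frac{g(x)^2}{|f'(x)|}+O(\varepsilon^3).
\]
By the definition of $\lambda$ and by \eqref{first},
\[
0\ge\int_{E_\varepsilon}|f+\varepsilon g|-\lambda\nrm{f+\varepsilon g}=\frac{\varepsilon^2}2Q(g,g)+O(\varepsilon^3).
\]
This proves \eqref{second}.

\medskip
\noindent{\bf Step 4: One increasing direction for each component.}
Define
\[
\eta_k(\theta)=\cot\frac{\theta-\xi_k}2\ \text{ on }\T,\qquad
\eta_k(x)=\frac{1-x^2}{x-\xi_k}\ \text{ on }[-1,1],\qquad g_k=f'\eta_k .
\]
Then $g_k\in V$. Indeed, for an inner component the pole of $\eta_k$ is cancelled by $f'(\xi_k)=0$, and for an end component $\eta_k$ is linear. Moreover, for an inner component,
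\begin{equation}\label{divide}
h\in V,\ h(\xi_k)=0\quad\Longrightarrow\quad h\eta_k\in V^+ .
\end{equation}
Note that $Q(g_k,g_l)=\sum_{x\in X}\kappa_xg_k(x)\eta_l(x)$.

\emph{Off-diagonal terms.} Let $k\ne l$. If one of the two components is inner, say $E_l$, then $g_k(\xi_l)=0$, and so $g_k\eta_l\in V^+$ by \eqref{divide}. If both are end components, then $g_k\eta_l=-(1-x^2)f'\in V^+$. In both cases \eqref{quad} gives $Q(g_k,g_l)=0$.

\emph{Inner components.} The value $g_k(\xi_k)$ is $2f''(\xi_k)$ on the circle and $(1-\xi_k^2)f''(\xi_k)$ on the interval. So $\gamma:=g_k(\xi_k)/f(\xi_k)<0$. We apply \eqref{divide} and \eqref{quad} to $g_k-\gamma f$ and obtain
\[
Q(g_k,g_k)=\gamma\sum_{x\in X}\kappa_xf(x)\eta_k(x)=\gamma t\sum_{l=1}^K\big(\eta_k(a_l)-\eta_k(b_l)\big).
\]
In the last step, the zeros of $f$ contribute nothing. The product $\kappa_xf(x)$ equals $t$ at a free left endpoint and $-t$ at a free right endpoint. Endpoints that are not free may be included, since $\eta_k(\pm1)=0$ on the interval.

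For the same reason, the last sum is the total increment of $\eta_k$ over the gaps of $E$. It therefore equals $\int_{\Omega\setminus E}\eta_k'$. The pole of $\eta_k$ lies in $E$, and $\eta_k'<0$ elsewhere; on the interval, $\eta_k'=-1-(1-\xi_k^2)/(x-\xi_k)^2$. Hence
\[
Q(g_k,g_k)=\gamma t\int_{\Omega\setminus E}\eta_k'>0 .
\]

\emph{End components.} Let $\xi_k=1$; the other case is symmetric. Then $h=g_k\eta_k=(1+x)^2f'$ lies in $\cP_{n+1}$ and vanishes at $-1$. Integrating $\int Hh'=0$ by parts gives
\[
Q(g_k,g_k)=H(1)h(1)=4(1-\lambda)|f'(1)|>0 .
\]

We have shown that the matrix $(Q(g_k,g_l))_{k,l}$ is diagonal with positive diagonal entries. If $K\ge2$, some nontrivial combination $g$ of $g_1$ and $g_2$ satisfies $\ell(g)=0$. It has $Q(g,g)>0$, which contradicts \eqref{second}. Hence $K=1$. \qed

\subsection{ROB Condition for Trigonometric Polynomials}

\begin{theorem}\label{robT}
Let $V=\cV_D$ and $s^*=2\pi/(D+2)$. The function
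\[
h(\theta)=\frac{\cos((D+2)\theta/2)}{\cos\theta-\cos(s^*/2)}\in\cV_D
\]
has exactly half of its $L^1$ norm on $I=[-s^*/2,s^*/2]$. For $0\le s\le s^*$,
\begin{equation}\label{twosided}
\frac{1-s/s^*}{C_0}\le\cM(s)\le1-\frac s{s^*} .
\end{equation}
\end{theorem}

\begin{proof}
Let $S(\theta)=\sgn\cos((D+2)\theta/2)$. It is constant on consecutive arcs of length $s^*$. By Lemma \ref{square} in Appendix \ref{appB}, $S$ and its translates are orthogonal to $\cV_D$.

The numerator of $h$ vanishes at $\pm s^*/2$, so $h\in\cV_D$. We have $Sh=|h|$ on $I$ and $Sh=-|h|$ off $I$. This proves the first assertion. Some subset of $I$ of measure $s$ carries at least the share $s/s^*$ of $\int_I|h|$, which gives the upper bound in \eqref{twosided}.

Let $0<s<s^*$ and take an extremal pair $(f,E)$. By Theorem \ref{interval}, $f$ may be taken real and $E$ is an arc whose closure contains no zero of $f$. Lemma \ref{cert}, applied with a translate of $S$, gives $\lambda(s)<1/2$. Letting $s\uparrow s^*$ for each fixed function, we obtain $\lambda(s^*)\le1/2$.

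It remains to make this quantitative. Put $u=s^*/4=\pi/(2(D+2))$. Then $\operatorname{arcosh}(\sec u)=\int_0^u\sec v\,dv\le u/\cos u$, and $\cos u\ge1-4u/\pi=D/(D+2)$. Therefore $T_D(\sec u)\le\cosh(\pi/2)=C_0$.

Let $f\in\cV_D$ have $\nrm f=1$, and let $f^\downarrow$ be the decreasing rearrangement of $|f|$. Put $y=f^\downarrow(s^*)$ and $A=\int_0^sf^\downarrow$. By \eqref{remez}, $A\le C_0sy$. Hence
\[
\frac12\ge\int_0^{s^*}f^\downarrow\ge A+(s^*-s)y\ge A\Big(1+\frac{s^*-s}{C_0s}\Big).
\]
It follows that
\[
1-2A\ge\frac{s^*-s}{C_0s+s^*-s}\ge\frac{1-s/s^*}{C_0}.\qedhere
\]
\end{proof}

\subsection{ROB Condition for Band-Limited Signals}

\begin{theorem}\label{robB}
Let $V=\cB_W$ and $s^*=1/W$.
\begin{itemize}
\item[(a)] For every $s>0$, the supremum defining $\lambda(s)$ is unchanged if $E$ is restricted to be the interval $[-s/2,s/2]$.
\item[(b)] The function $h(x)=\cos(\pi Wx)/(1-4W^2x^2)$ belongs to $\cB_W$ and has exactly half of its $L^1$ norm on $[-s^*/2,s^*/2]$. The bounds \eqref{twosided} hold for $0\le s\le s^*$.
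\end{itemize}
\end{theorem}

\begin{proof}
By dilation we may assume $W=1$. For $f\in\cB_1$ and an even integer $L$, put $f_L(x)=\sum_{k\in\mathbb Z}f(x+kL)$. Its Fourier coefficients are $\hat f(j/L)/L$. They vanish for $|j|\ge L/2$, because $\hat f$ is continuous. So, after rescaling the period to $2\pi$, the function $f_L$ lies in $\cV_{L-2}$.

For $L\ge4$, let $\lambda_L(s)$ be the concentration function of this space, with lengths measured in the variable $x$. In that variable the threshold of Theorem \ref{robT} is exactly $1$. Since $\int_{-L/2}^{L/2}|f_L-f|\le\int_{|x|>L/2}|f|\to0$, we get
\begin{equation}\label{limit}
\lambda(s)\le\liminf_{L\to\infty}\lambda_L(s).
\end{equation}
Together with Theorem \ref{robT}, this proves the lower bound in \eqref{twosided}.

The function $h$ has $\hat h(\xi)=\frac\pi2\cos(\pi\xi)$ for $|\xi|\le1/2$, and $\hat h(\xi)=0$ otherwise. Its periodization $h_2$ is constant, so $\int h(x)\sgn\cos(\pi x)\,dx=0$. The integrand equals $|h|$ on $[-1/2,1/2]$ and $-|h|$ elsewhere. This proves the half-mass property, and the upper bound in \eqref{twosided} follows as before.

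For (a), take $L>s$. Theorem \ref{interval} and a translation give an $L$-periodic function $p$ that attains $\lambda_L(s)$ on $[-s/2,s/2]$. Let
\[
\varphi(x)=\Big(\frac{\sin(\pi x/L)}{\pi x/L}\Big)^2 .
\]
Then $\sum_k\varphi(x+kL)=1$, and $\hat\varphi$ is supported in $[-1/L,1/L]$. The frequencies of $p$ have modulus at most $1/2-1/L$. So $p\varphi\in\cB_1$, and $\nrm{p\varphi}=\int_0^L|p|$. The share of this norm on $[-s/2,s/2]$ is at least $\varphi(s/2)\lambda_L(s)$. Since $\varphi(s/2)\to1$ as $L\to\infty$, (a) follows from \eqref{limit}.
\end{proof}

\subsection{ROB Condition for Algebraic Polynomials}

Put $M=n+2$ and $y_j=\cos(j\pi/M)$ for $0\le j\le M$. The points $y_1,\dots,y_{n+1}$ are the zeros of the Chebyshev polynomial $U_{n+1}$ of the second kind. They divide $[-1,1]$ into $n+2$ \emph{cells}, of lengths
\begin{equation}\label{cells}
y_{j-1}-y_j=2\sin\frac{(2j-1)\pi}{2M}\,\sin\frac\pi{2M}\ \ge\ 1-y_1 .
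\end{equation}

\begin{theorem}\label{robP}
Let $V=\cP_n$ and $s^*=1-y_1$. The polynomial $h=U_{n+1}(x)/(x-y_1)$ has exactly half of its $L^1$ norm on $[y_1,1]$, and $\cM(s)>0$ for all $s<s^*$.
\end{theorem}

\begin{proof}
By Lemma \ref{square}, $S=\sgn U_{n+1}$ is orthogonal to $\cP_n$. We have $Sh=|h|$ on $[y_1,1]$ and $Sh=-|h|$ elsewhere, which proves the first assertion.

Suppose that the second assertion fails. The function $\lambda$ is continuous, by equivalence of norms on $\cP_n$, and $\lambda(0)=0$. So $\lambda(s)=1/2$ for some $0<s<s^*$. Take an extremal pair $(f,E)$ as in Theorem \ref{interval}, with $f$ real.

By Lemma \ref{cert} and \eqref{cells}, the interval $E$ is not contained in a cell. So it is an inner component $(a,b)$, and $a<y_j<b$ for some $1\le j\le n+1$. After a reflection we may assume $y_j\ge0$. Also $b<y_{j-1}$, by \eqref{cells}.

\textbf{Case 1: $j\ge2$.} Then $3\le2j-1<M$, and \eqref{cells} gives
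\[
y_{j-1}-y_j\ge y_1-y_2=\big(1+2\cos(\pi/M)\big)s^*>2s^* .
\]
Let $\rho=(1+b)/(1+y_{j-1})$, so that $1/2<\rho<1$. Define $\widetilde S(x)=S((x+1)/\rho-1)$ on $[-1,2\rho-1]$, and $\widetilde S=0$ elsewhere. An affine change of variable shows that $\widetilde S$ is orthogonal to $\cP_n$. It is constantly $1$ or $-1$ on an interval with right endpoint $b$ and length $\rho(y_{j-1}-y_j)>s^*$. Lemma \ref{cert} gives $\lambda(s)<1/2$, a contradiction.

\textbf{Case 2: $j=1$.} Since $\lambda(s)=1/2$, the function $2H$ from Step 3 takes the values $\pm1$. It is orthogonal to $\cP_n$, and it changes sign exactly at $a$, at $b$ and at the $n$ zeros of $f$.

As $E$ is an inner component, $f$ has a zero in $(b,1)$. So at least two of the $n+2$ sign changes lie in the first cell. Hence one of the other $n+1$ cells, say $I$, has no sign change in its interior. Choose $\sigma\in\{\pm1\}$ such that $S-2\sigma H=0$ on $I$. On every other cell, $S-2\sigma H$ is either zero or has the sign of $S$.

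There are $n+1$ cells other than $I$, so some nonzero $p\in\cP_n$ has the sign of $S$ in the interior of each of them. Then $(S-2\sigma H)p\ge0$, and its integral is zero. Thus $S=2\sigma H$ almost everywhere. This is impossible, because $H$ jumps at $b$ and $S$ does not.
\end{proof}

\section{Proof of Main Results}\label{proofs}

\subsection{Recovery Guarantees and Their Sharpness}

\begin{proof}[Proof of Theorems \ref{thmB}--\ref{thmP}]
For the error bounds, we insert the lower bounds on $\cM(s)$ from Theorems \ref{robT}, \ref{robB} and \ref{robP} into Lemma \ref{sep}. Each of these theorems also provides a function $h$ with half of its norm on an interval $I$ of length $s^*$. For $s\ge s^*$, we apply Lemma \ref{attack} with an interval $T\supset I$ of length $\min(s,|\Omega|)$. This gives the failure statements.
\end{proof}

\subsection{Recovery Guarantee for Sampled Measurements}

\begin{proof}[Proof of Corollary \ref{cor}]
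The proofs of Lemmas \ref{sep} and \ref{attack} apply to counting measure. They show that every pattern of $k$ errors is corrected if and only if
\begin{equation}\label{nsp}
\sum_{i\in J}|f(\theta_i)|<\sum_{i\notin J}|f(\theta_i)|\qquad\text{for all }f\in\cV_D\setminus\{0\}\text{ and }|J|\le k .
\end{equation}

\emph{Lower bound.} Let $0\le k\le m/(N+1)-4$. Let $F$ be the step function equal to $|f(\theta_i)|$ on the arc of length $2\pi/m$ centered at $\theta_i$. By \eqref{bern},
\[
\nrm{F-|f|}\le\frac\pi m\nrm{f'}\le\frac{\pi D}{2m}\nrm f .
\]
Let $E$ be the union of the arcs indexed by $J$. Then $|E|\le s:=2\pi k/m$ and $1-s/s^*\ge4(N+1)/m$. By Theorem \ref{robT},
\[
\int_{E^c}F-\int_EF\ge\Big(\frac{4(N+1)}{C_0m}-\frac{\pi D}{2m}\Big)\nrm f>0,
\]
since $4/C_0>1.59>\pi/2$. This is \eqref{nsp}.

\emph{Upper bound.} We use a block argument, in the spirit of the bound of McMullen and Shephard \cite{MS} for planar diagrams. Cut the circle, at points that are not nodes, into $D+2=N+1$ arcs, each containing between $1$ and $\lceil m/(N+1)\rceil$ nodes.

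Let $v_l(f)$ be the sum of $f$ over the nodes of the $l$-th arc. Changing the lift of an arc to $\R$ changes $v_l$ at most by a sign. The real elements of $\cV_D$ form a space of dimension $D+1$, so there is a nontrivial real relation $\sum_ld_lv_l=0$. Label the arcs as $(c_{l-1},c_l)$, with $c_0<\dots<c_{D+2}=c_0+2\pi$, in such a way that $|d_{D+2}|$ is the smallest of the $|d_l|$.

For $l\le D+1$, choose $\sigma_l\in\{\pm1\}$ with $\sigma_ld_l=|d_l|$. For $1\le l\le D$, put $c_l'=c_l$ if $\sigma_l\ne\sigma_{l+1}$, and $c_l'=c_0$ otherwise. For a suitable choice of the overall sign,
\[
f(\theta)=\pm\prod_{l=1}^D\sin\frac{\theta-c_l'}2\in\cV_D
\]
has sign $\sigma_l$ on the $l$-th arc for every $l\le D+1$. Let $\mu_l>0$ be the sum of $|f|$ over the nodes of the $l$-th arc. The relation gives
\[
\sum_{l\le D+1}|d_l|\mu_l\le|d_{D+2}|\,\mu_{D+2}.
\]
If $d_{D+2}=0$, then all $d_l$ vanish, which is excluded. Dividing by $|d_{D+2}|$ gives $\sum_{l\le D+1}\mu_l\le\mu_{D+2}$. So \eqref{nsp} fails for the nodes of the last arc.
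\end{proof}

\section{Examples for the Sharp Thresholds}\label{examples}

The table compares the thresholds with the sufficient conditions discussed in the introduction.

\begin{center}
\begin{tabular}{lll}
\hline
Signal space & Earlier sufficient condition & Sharp condition\\
\hline
Band of length $W$ & $Ws<1/2$; $Ws<0.924$ & $Ws<1$\\
$N$ frequencies on $\T$ & $s/2\pi<1/(2N)$ & $s/2\pi<1/(N+1)$\\
Degree $n$ on $[-1,1]$ & $s<(n+1)^{-2}$ & $s<1-\cos\frac\pi{n+2}$\\
\hline
\end{tabular}
\end{center}

The smallest cases can be checked by hand. For $N=3$, the extremal function is a multiple of $\cos\theta+2^{-1/2}$. Its mass on $[-\pi/4,\pi/4]$ is $\sqrt2(1+\pi/4)$, and so is its mass on the rest of the circle. This gives the fraction $1/4$. The two-peak function $\cos\theta$ needs the larger fraction $1/3$.

For $n=1$, the extremal polynomial is a multiple of $x+1/2$. It has mass $5/8$ on $[1/2,1]$ and total mass $5/4$, which gives $s^*=1/2$. The two-peak polynomial $x$ needs the larger length $2-\sqrt2$.

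\appendix
\section*{Appendix}

\section{Nonnegative Factors}\label{appA}

\begin{lemma}\label{factor}
Let $f\neq0$ be real.
\begin{itemize}
\item[(a)] If $f\in\cV_D$ has fewer than $D$ distinct zeros on $\T$, then $f=qr$ with $q\in\cV_{D-2}$ real, $r\in\cV_2$ and $r\ge0$.
\item[(b)] If $f\in\cP_n$ has fewer than $n$ distinct zeros in $(-1,1)$, then $f=qr$ with $q$ real and $r\ge0$ on $[-1,1]$, where $(q,r)\in\cP_{n-2}\times\cP_2$ or $(q,r)\in\cP_{n-1}\times\cP_1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $e^{iD\theta/2}f(\theta)=P(e^{i\theta})$ with $\deg P\le D$. Since $f$ is real, $P(\zeta)=\zeta^D\overline{P(1/\bar\zeta)}$. So the zeros of $P$ are symmetric under $\zeta\mapsto1/\bar\zeta$, and $\deg P<D$ exactly when $P(0)=0$.

Under the hypothesis, $P$ has either a multiple zero $\zeta_0$ on the unit circle or a zero $\zeta_0$ with $|\zeta_0|<1$. In both cases $(\zeta-\zeta_0)(1-\bar\zeta_0\zeta)$ divides $P$, and the quotient has degree at most $D-2$. On the unit circle this factor equals $\zeta|\zeta-\zeta_0|^2$. Take $r=|e^{i\theta}-\zeta_0|^2$.

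(b) If $f$ has a nonreal or multiple zero $\zeta_0$, take $r=|x-\zeta_0|^2$. If it has a real zero with $|\zeta_0|\ge1$, take $r=|x-\zeta_0|$, which is linear on $[-1,1]$. In the remaining case $\deg f<n$, and we take $r=1$.
\end{proof}

\section{Orthogonality of Square Waves}\label{appB}

\begin{lemma}\label{square}
Every translate $S$ of $\sgn\cos((D+2)\theta/2)$ satisfies $\int_\T Sf=0$ for $f\in\cV_D$. Also $\int_{-1}^1p\,\sgn U_{n+1}=0$ for $p\in\cP_n$.
\end{lemma}

\begin{proof}
Let $\tau=2\pi/(D+2)$, so that $S(\theta+\tau)=-S(\theta)$. For $\nu=j-D/2$ with $0\le j\le D$, the function $Se^{i\nu\theta}$ is $2\pi$-periodic. Translation by $\tau$ multiplies its integral by $-e^{i\nu\tau}$. This factor differs from $1$ because $|\nu\tau|<\pi$, so the integral is zero.

For the second statement, substitute $x=\cos\theta$. The integral becomes
\[
\frac12\int_{-\pi}^{\pi}p(\cos\theta)\sin\theta\,\sgn\sin((n+2)\theta)\,d\theta .
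\]
Since $p(\cos\theta)\sin\theta\in\cV_{2n+2}$, the first statement applies with $D=2n+2$.
\end{proof}

\end{document}
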